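\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}\newcommand{\bP}{\mathbb P}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathsf E}\newcommand{\sX}{\mathsf X}\newcommand{\sY}{\mathsf Y}
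\newcommand{\sZ}{\mathsf Z}\newcommand{\ft}{\mathfrak t}\newcommand{\fa}{\mathfrak a}
\newcommand{\BB}{\mathbf B}\newcommand{\an}{\mathrm{an}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Map}{\underline{\mathrm{Map}}}\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\HP}{\mathrm{HP}}\newcommand{\cHP}{\mathcal{HP}}
\newcommand{\Ell}{\mathrm{Ell}}\newcommand{\El}{\mathcal{E}ll}
\newcommand{\Tate}{\widehat{\Gamma}}\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Elliptic Periodic Cyclic Homology of Artin Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the elliptic periodic cyclic homology of any complex Artin stack of finite type with affine stabilizers, possibly singular or derived, is the Lurie--Gepner--Meier elliptic cohomology of its underlying orbispace. The equivalence is multiplicative and holds in families of elliptic curves. It follows that complexified equivariant TMF is the cohomology, in large degrees, of powers of the Hodge bundle on a stack of maps from unmarked genus one curves.
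\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we compute elliptic periodic cyclic homology for all complex Artin stacks of finite type with affine stabilizers. This invariant was introduced by Sibilla and Tomasini \cite{ST}. One takes functions on the stack of \emph{quasi-constant} maps from an elliptic curve $E$ to a quotient stack, and then Tate fixed points for the translation action of $E$. Their main result \cite[Theorem G]{ST} concerns a torus $T$ acting on a smooth quasi-projective complex variety $X$. It identifies the sheaf $\cHP_E([X/T])$ with Grojnowski's equivariant elliptic cohomology of $X^\an$. They conjecture the same for reductive groups \cite[\S7]{ST}.

We remove the hypotheses on the variety and on the group, and we do not ask the stack to be a quotient. We also allow the curve to vary.

\subsection*{\emph{Equivariant elliptic cohomology}}
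Grojnowski's theory \cite{Gr} is defined for connected compact groups and a fixed complex elliptic curve. Following Lurie \cite{Lu1}, Gepner and Meier \cite{GM} attach to an oriented spectral elliptic curve a cohomology theory on all orbispaces. The universal curve gives equivariant topological modular forms. This theory is the topological side of our comparison.

Two lines of work have continued \cite{ST}. Bouaziz and Khan \cite{BK1,BK2} define elliptic loop spaces of perfect stacks by Tannakian methods, and obtain an equivariant cohomology theory over very general bases. Over $\bC$, and for connected reductive groups, it lifts Grojnowski's theory to the stack of bundles. They also recover the sheaf $\cO^{\mathrm{top}}$ from the value of their theory at a point. Forero-Pulido and Tomasini \cite{FT} extend the construction of \cite{ST} to families of cubics. For torus actions on smooth quasi-projective varieties, they identify the fibre at each elliptic curve with Grojnowski's sheaf, and they state the expectation that their theory agrees over $\bC$ with that of \cite{GM}. Theorems \ref{B} and \ref{C} below give such a comparison over the moduli stack of elliptic curves. The corresponding results for K-theory go back to Halpern-Leistner--Pomerleano \cite{HLPo} and, for singular stacks, to Khan \cite{Kh}.

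\subsection*{\emph{Homogeneous maps}}
In this paper a \emph{stack} is a derived Artin $1$-stack, almost of finite type over $\bC$, whose truncation is quasi-separated and has affine stabilizers. Let $E$ be an elliptic curve over a smooth $\bC$-algebra $k$. We assume that its Hodge bundle $\omega$ is trivial, as is true locally, and let $u$ generate $H^2(BE,\cO)$. If $E$ acts on $M$, the Tate fixed points of $\cO(M)$ are
$$\Tate(M,\cO)=\Gamma([M/E],\cO)[u^{-1}].$$
We call a map from an elliptic curve to a stack $\cX$ \emph{homogeneous} if it is isomorphic to all of its translates. For smooth quasi-projective torus quotients these are the quasi-constant maps (Lemma \ref{lem:qc}). Our first result says that the Tate construction sees no other maps.

\begin{introthm}[Propositions \ref{prop:open}, \ref{prop:L} and \ref{prop:loc}]\label{A}
For every stack $\cX$, the homogeneous maps form a quasi-compact open substack $L\cX\subset\Map(E,\cX)$. If $M$ is any quasi-compact $E$-invariant open substack containing $L\cX$, then $\Tate(M,\cO)\simeq\Tate(L\cX,\cO)$.
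\end{introthm}

We set $\HP_E(\cX)=\Tate(L\cX,\cO)$ and $R=\HP_E(\pt)$.

\subsection*{\emph{Main theorems}}
A stack $\cX$ has an underlying orbispace $\Pi\cX$. Its fixed points for a compact abelian group with complexification $A$ are the homotopy type of $\Map(BA,\cX)$. If $G$ has maximal compact subgroup $G^c$, then $\Pi[X/G]$ is the orbispace of the $G^c$-space $X^\an$.

\begin{introthm}[Theorem \ref{thm:main}]\label{B}
The spectral elliptic curve $\sE=E^\vee\times_k\Spec R$ has a canonical orientation. Let $\El$ be the associated elliptic cohomology theory. For every stack $\cX$ there is an equivalence of $E_\infty$-algebras over $R$
$$\HP_E(\cX)\simeq\El(\Pi\cX),$$
natural in $\cX$ and in $(k,E)$. If $\cX=[X/G]$, with $G$ any linear algebraic group, it comes from an equivalence of Zariski sheaves of $E_\infty$-algebras on the stack $LBG$ of homogeneous $G$-bundles.
\end{introthm}

Here $G$ may be disconnected or non-reductive, and all components of $LBG$ are included.

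Let $\mathrm{TMF}_\bC$ be the theory of \cite{GM} for the base change to $\bC$ of the universal oriented elliptic curve. Let $\mathfrak M_1(\cX)$ be the derived stack of maps to $\cX$ from smooth proper curves of genus one, with no marked point.

\begin{introthm}[Section \ref{sec:tmf}]\label{C}
Let $\cX$ be a stack, and let $\mathfrak W\subset\mathfrak M_1(\cX)$ be a quasi-compact open substack containing the homogeneous maps. There is an integer $d$ such that
$$\mathrm{TMF}^{\,i}_\bC(\Pi\cX)\cong H^{i+2n}(\mathfrak W,\omega^{n})\qquad\text{whenever } i+2n\ge d.$$
\end{introthm}

Finally we return to Grojnowski's sheaf.

\begin{introthm}[Section \ref{sec:G}]\label{D}
Let $k=\bC$. Let $G$ be a connected reductive group with maximal torus $T$ and Weyl group $W$, acting on a separated scheme $X$ of finite type. There are equivalences of sheaves of algebras on $E_T/W$
$$\cHP^{int}_E([X/G])\simeq\cHP_E([X/T])^W\simeq\El^{\mathrm{Groj}}_G(X^\an).$$
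\end{introthm}

For $X$ smooth and quasi-projective, this is Theorem G of \cite{ST} together with the conjecture of \cite[\S7]{ST}. The passage from $G$ to $T$ overlaps with \cite{BK2}, and we claim no priority for it.

Our proof does not use the comparison theorems of \cite{ST,BK2,FT}. We first treat the stacks $BA\times S$, with $A$ diagonalizable and $S$ affine. On these, both theories can be reconstructed from first Chern classes, by a variant of the Picard duality of \cite{GM}. This gives the orientation and a comparison map for all stacks. We then show that the map is an equivalence by a d\'evissage in the style of Thomason \cite{Th}. The descent properties that this requires are known for the periodic cyclic homology of schemes \cite{Go,CHSW}. Most of them are deduced here from one lemma, a version with coefficients of Goodwillie's use of the Cartan homotopy formula \cite{Go}. Divisors are handled by deformation to the normal bundle, as in \cite{MV}.

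\section{Preliminaries}

We keep the conventions of the introduction, so that $\omega=H^0(E,\Omega_{E/k})$ is free. We write $E^\vee$ for the dual curve. For a diagonalizable group $A$ over $\bC$ with character group $\hat A$ we set $E_A=\mathrm{Hom}(\hat A,E^\vee)$. Functors and fibre products are derived unless we say otherwise. Degrees are cohomological, and $t_0$ denotes classical truncation.

\subsection{Mapping stacks}
Pushforward along a map of stacks has finite cohomological dimension, and satisfies base change and the projection formula \cite[Theorem 1.4.2, Corollary 1.4.5]{DG}.

The functor $\Map(E,\cX)$ sends a derived $k$-algebra $C$ to the space of maps $E_C\to\cX$. Its truncation is a quasi-separated Artin stack, locally of finite type, with affine stabilizers \cite[Theorem 1.2]{HR2}. Let $\pi$ and $\mathrm{ev}$ be the projection and the evaluation map on $E\times_k\Map(E,\cX)$. The functor $\pi^*$ has the left adjoint $\pi_+=\pi_*(-\otimes\Omega_{E/k})[1]$. For $V\in\QCoh(\cX)$ put
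$$V_E=\pi_+\mathrm{ev}^*V.$$
This complex is $E$-equivariant, and it is connective if $V$ is. The cotangent complex of $\Map(E,\cX)$ over $k$ is $(\bL_\cX)_E$ \cite[Proposition 5.1.10]{HLPr}. By Lurie's criterion \cite[Appendix C]{TV1}, the quasi-compact open substacks of $\Map(E,\cX)$ are stacks in our sense.

\subsection{The Tate construction}
We have $H^*(BE,\cO)=\Sym(\omega^{-1}[-2])$. Thus $R=\Gamma(BE,\cO)[u^{-1}]$ is even, with $\pi_{2n}R=\omega^n$. The pushforward of $\cO$ along $\Spec k\to BE$ is the cone of $u:\cO[-2]\to\cO$.

Let $M$ be a stack over $k$ with an action of $E$. An \emph{equivariant complex} on $M$ is a bounded above object $\cF$ of $\QCoh([M/E])$, and we set
$$\Tate(M,\cF)=\Gamma([M/E],\cF)[u^{-1}].$$
This does not depend on the choice of $u$. By descent, $\Gamma([M/E],\cF)$ is the cobar complex of the $\cO(E)$-comodule $\Gamma(M,\cF)$. So $\Tate$ is the Tate construction for the circle action that \cite{ST} obtains from $\cO(E)\simeq\cO(S^1)$.

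We say that a tower $\cF\to\cF_n$ \emph{converges} if the fibre of $\cF\to\cF_n$ lies in degrees $\le a_n$, with $a_n\to-\infty$.

\begin{lemma}\label{lem:tate}
Let $d$ be the cohomological dimension of $M$.
\begin{enumerate}
\item If $\cF$ lies in degrees $\le a$, then $H^i([M/E],\cF)=H^i\Tate(M,\cF)$ for $i\ge a+d$.
\item If $\cF\to\cF_n$ converges and $\Tate(M,\cF_n)=0$ for all $n$, then $\Tate(M,\cF)=0$.
\item $\Tate(M,-)$ commutes with uniformly bounded filtered colimits.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone of $u$ on $\Gamma([M/E],\cF)$ is $\Gamma(M,\cF)$, which lies in degrees $\le a+d$. This gives (1). In (2) we have $\cF=\lim\cF_n$, and the $\cF_n$ lie in degrees $\le a$ for a fixed $a$. By (1) and the Milnor sequence, $H^i([M/E],\cF)=0$ for $i>a+d$. Statement (3) holds already for $\Gamma([M/E],-)$, since $[M/E]$ is quasi-compact and quasi-separated.
\end{proof}

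\begin{definition}
An equivariant complex $\cF$ is \emph{negligible} if $\Tate(M,\cF\otimes\cG)=0$ for every equivariant complex $\cG$.
\end{definition}

Negligible complexes form a thick tensor ideal, which contains the cone of $u$. By the projection formula they are preserved by pullback and pushforward along equivariant maps. By Lemma \ref{lem:tate}(2) they are closed under limits of convergent towers, and it suffices to test bounded $\cG$. By Lemma \ref{lem:tate}(3) they are then closed under filtered colimits of uniformly bounded Tor-amplitude.

\begin{lemma}\label{lem:HKR}
Let $S$ be a classical affine scheme of finite type over $\bC$. There is an equivalence of $E_\infty$-algebras $R^{S^\an}\simeq\Tate(\Map(E,S),\cO)$, natural in $S$ and $(k,E)$. For $n\neq0$, the weight $n$ part of $\cO(\Map(E,\bG_m))$ is negligible on $\Spec k$.
\end{lemma}

\begin{proof}
Let $\mathbb V$ be the vector group of $\omega$. The universal vector extension $E^\natural$ of $E$ gives a homomorphism $E\to B\mathbb V$, which is an equivalence on derived functions. Hence $\Map(E,S)=\Map(B\mathbb V,S)$, and the invariants for $E$ and for $B\mathbb V$ are computed by the same cobar complex.

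By the HKR theorem \cite{TV2,BZN1}, the functions on $\Map(B\bG_a,S)$, with their action of $B\bG_a\rtimes\bG_m$, form the graded algebra $\bigoplus_j\wedge^j\bL_S[j]$ with its de Rham differential. For $S=\bG_m$ the weight $n$ part is $t^n\mapsto nt^{n-1}dt$. If $n\ne0$ this is a shift of the cone of $u$, which proves the second claim.

The invariants of $B\bG_a\rtimes\bG_m$ are the Hodge-completed derived de Rham algebra $\lim_m\dR_S/F^m$. This algebra is $C^*(S^\an;\bC)$ by \cite{Bh}. Since $\mathbb V$ is the twist of $\bG_a$ by a $\bG_m$-torsor, pullback gives a natural map of algebras
$$C^*(S^\an;\bC)\otimes R\longrightarrow\Tate(\Map(E,S),\cO)=\prod_{n\in\bZ}\lim_m\,\big((\dR_S/F^m)\otimes_\bC\omega^n\big)[2n].$$
It is an equivalence provided that each tower $H^i(\dR_S/F^m)$ is pro-constant. The terms of this tower have countable dimension, and its $\lim$ and $\lim^1$ are finite dimensional. If the images in some term $Q$ did not stabilize, then $\lim^1$ would surject onto the cokernel of the map from $Q$ to its completion along these images. That cokernel has uncountable dimension. So the tower is Mittag-Leffler with finite dimensional limit, and hence pro-constant.
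\end{proof}

\subsection{Orbispaces}
An \emph{orbispace} is, for us, a presheaf of spaces on the global orbit category $\mathrm{Orb}$ of compact abelian Lie groups \cite[\S2]{GM}. Elliptic cohomology is Kan extended from abelian groups, so this restriction loses nothing. Every topological stack defines an orbispace. We index the objects $\BB A$ of $\mathrm{Orb}$ by diagonalizable groups $A$, through their maximal compact subgroups.

For a presheaf $F$ on connected affine $\bC$-schemes of finite type, put $|F|=\colim_{S\to F}S^\an$. This functor preserves colimits and finite products, factors through \'etale sheafification, and sends a scheme to its analytic homotopy type \cite[\S3]{Bl}.

Let $\cB$ be the full subcategory of stacks $b=BA\times S$, with $A$ diagonalizable and $S$ a connected classical affine scheme. The topological stack $b^\an$ has orbispace $\BB A\times S^\an$. We define
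$$\Pi\cX=\colim_{b\to\cX}\,b^\an,\qquad \cX^A=t_0\Map(BA,\cX).$$
The functor $\cX^A$ is an Artin stack locally of finite type \cite[Theorem 5.10]{AHR}.

\begin{lemma}\label{lem:Pi}
There is a natural equivalence $|\cX^A|\simeq(\Pi\cX)(\BB A)$. If a linear algebraic group $G$ acts on a separated scheme $X$ of finite type, then $\Pi[X/G]$ is the orbispace of $[X^\an/G^c]$.
\end{lemma}

\begin{proof}
There are natural maps $|\cX^A|\to(\Pi\cX)(\BB A)\to\cX^\an(\BB A)$. Let $\cX=[X/G]$. Homomorphisms $\rho:A\to G$ correspond to continuous homomorphisms $A^c\to G^\an$, and both kinds are rigid up to conjugacy. So the composite is an equivalence, its source and target both being
$$\coprod_{[\rho]}\big((X^{\rho})^\an\big)_{hZ_G(\rho)}.$$
The same formula holds for $[X^\an/G^c]$, because a compact subgroup of $G^\an$ has contractible fixed locus in $G^\an/G^c$.

In particular the first map is an equivalence on $\cB$. Its source and target are colimit-preserving functors of the presheaf on $\cB$ defined by $\cX$. Hence it is always an equivalence. For quotient stacks the second map is then an equivalence too.
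\end{proof}

\subsection{Elliptic cohomology of orbispaces}
Abelian group objects are understood in the strict sense, as product-preserving functors on lattices. In spaces they are connective $\bZ$-modules. Put $\sE=E^\vee\times_k\Spec R$. A \emph{preorientation} is a map of abelian group objects $e:BS^1\to\sE(R)$. It gives a loop $S^1\to\Omega\sE(R)$, and it is an \emph{orientation} if the resulting map $\Spec R^{S^1}\to\Omega\sE$ is an equivalence \cite[\S4.3]{Lu2}.

From $e$, Gepner and Meier \cite[\S3]{GM} construct a product-preserving functor $\Ell$ from $\mathrm{Orb}$ to nonconnective spectral schemes over $R$. It has the following properties.
\begin{enumerate}
\item[(E1)] $\Ell(\BB A)=E_A\times_k\Spec R$, functorially in the group $A$.
\item[(E2)] The induced map $BS^1=\mathrm{Map}(\pt,\BB\bG_m)\to\sE(R)$ is $e$.
\end{enumerate}
The functor is extended to orbispaces by colimits. An open subset $U$ of $\Ell(Y)$ is thus a compatible family of open subsets $U_y\subset E_A$, indexed by the maps $y:\BB A\to Y$. We put
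$$\El(Y;U)=\lim_{y}\Gamma(U_y,\cO_{\Ell(\BB A)}),$$
and omit $U$ when it is everything. For fixed $U$, this sends colimits of orbispaces over $Y$ to limits.

\section{Homogeneous maps}

\subsection{Openness}
Let $K$ be an algebraically closed field over $k$, and let $f:E_K\to\cX$ be a map. Its stabilizer $\Gamma_f$ in $[\Map(E,\cX)/E]$ is an algebraic group, and the projection $\Gamma_f\to E_K$ has affine kernel. The map $f$ is \emph{homogeneous} if this projection is surjective. In characteristic zero, surjectivity can be tested on Lie algebras. Therefore $f$ is homogeneous if and only if its derivative
$$df\in\Ext^0(f^*\bL_\cX,\Omega_{E_K})$$
vanishes.

\begin{lemma}\label{lem:factor}
Any finite collection of homogeneous maps $f_i:E_K\to\cX_i$ factors through a single homogeneous map $q:E_K\to BH_K$ with the following properties. The group $H$ is $A\times\bG_a$ with $A$ diagonalizable, the line bundles $q^*\chi$ for $\chi\in\hat A$ have degree zero, and $q_*\cO=\cO$.
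\end{lemma}

\begin{proof}
An algebraic group has a largest subgroup with only constant functions, its anti-affine part. This subgroup is connected, commutative and normal, and the quotient by it is affine \cite{Br}. Let $\tilde E$ be the anti-affine part of the fibre product over $E_K$ of $E_K^\natural$ and the groups $\Gamma_{f_i}$. Since $E_K^\natural$ is anti-affine, $\tilde E$ surjects onto it.

The kernel $H$ of $\tilde E\to E_K$ is affine and commutative, so it is the product of a diagonalizable group $A$ and a vector group. The quotient $\tilde E/A$ is an anti-affine vector extension of $E_K$, hence a quotient of $E_K^\natural$. It also surjects onto $E_K^\natural$. So the two are equal, and $H=A\times\bG_a$. Each $f_i$ descends along $q:E_K\to[E_K/\tilde E]=BH_K$, and $q$ is homogeneous.

The pushforward of $\cO_{\tilde E}$ to $E_K$ is $\bigoplus_\chi q^*\chi\otimes\cO_{E_K^\natural}$. The bundles $q^*\chi$ are translation invariant, so they have degree zero. For $\chi\ne1$ they are non-trivial, since $\tilde E$ is anti-affine. As $\cO_{E_K^\natural}$ is a union of iterated extensions of $\cO_{E_K}$, only $\chi=1$ contributes to cohomology. Finally $\Gamma(E_K^\natural,\cO)=K$ by \cite[\S2.4]{La}. Thus $\Gamma(\tilde E,\cO)=K$, which says that $q_*\cO=\cO$.
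\end{proof}

\begin{proposition}\label{prop:open}
The homogeneous maps form an open substack $L\cX$ of $\Map(E,\cX)$.
\end{proposition}

\begin{proof}
We may assume that $\cX$ is classical. Let $f:E_C\to\cX$ be a family over a finitely generated $k$-algebra $C$. Then $df$ is an element of the finitely generated $C$-module $N=\Ext^0(f^*\bL_\cX,\Omega_{E_C/C})$. Suppose that $f$ is homogeneous at $w\in\Spec C$. It suffices to show that $df$ vanishes in $N_w$.

Choose a flat local map from $C_w$ to a complete Noetherian local ring $(D,\mathfrak m)$ with algebraically closed residue field $K$, and put $D_n=D/\mathfrak m^n$. By duality $N=\Ext^0_C(P,C)$, where $P$ is a bounded above complex of finite free modules. Hence $N\otimes_CD=\lim_n\Ext^0_C(P,D_n)$. It is therefore enough to show that $df$ vanishes over every $D_n$.

Write $f_K=g\circ q$ as in Lemma \ref{lem:factor}. Torsors on a curve are unobstructed, so $q$ lifts to compatible maps $q_n:E_{D_n}\to BH_{D_n}$. The problems of extending $g$ and $f_K$ from $D_n$ to $D_{n+1}$ are governed by $\mathrm{RHom}(g^*\bL_\cX,\cO)$ and $\mathrm{RHom}(f_K^*\bL_\cX,\cO)$, tensored with $\mathfrak m^n/\mathfrak m^{n+1}$. Pullback identifies these complexes, because $q_*\cO=\cO$. By induction, $f_{D_n}$ factors through $q_n$.

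So $df_{D_n}$ factors through $dq_n$, which is the Atiyah class in $H^1(E_{D_n},\Omega\otimes\mathrm{Lie}\,H)$. Its components along $A$ are the degrees of the bundles $q_n^*\chi$, and these vanish. Its component along $\bG_a$ lies in the image of $d:H^1(\cO)\to H^1(\Omega)$, which is zero.
\end{proof}

Every open substack of $L\cX$ is $E$-invariant, since translations fix the points of $L\cX$. We have $LBA=E_A\times BA$. By \cite{At}, $LB\mathrm{GL}_n$ is the stack of semistable vector bundles of rank $n$ and degree zero.

\subsection{Basic properties}
Several parts of the next statement have counterparts for the loop spaces of \cite{BK1}.

\begin{proposition}\label{prop:L}\leavevmode
\begin{enumerate}
\item $L$ preserves fibre products.
\item $L$ preserves affine maps, closed immersions, open immersions and open covers. If $\cZ\subset\cX$ is closed, then $L(\cX\setminus\cZ)=L\cX\setminus L\cZ$. If $V$ is connective and almost perfect on $\cX$, then $L(\Spec\Sym V)=\Spec\Sym V_E$ over $L\cX$.
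\item $L$ sends projective maps to proper maps, and smooth maps to maps of finite Tor-amplitude.
\item $L\cX$ is quasi-compact.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q$ and $\tilde E$ be as in Lemma \ref{lem:factor}, and let $Y$ be an affine $K$-scheme with an action of $H$. A lift of $q$ to $[Y/H]$ is an equivariant map $\tilde E\to Y$. Such a map is constant, so the lift factors through $q$ and is homogeneous.

For (1), we must show that a map to $\cX_1\times_{\cX_0}\cX_2$ with homogeneous projections is homogeneous. Factor both projections through one $q$, and apply the previous remark to the pullback of the diagonal of $\cX_0$ to $BH_K$. That pullback is affine over $BH_K$ because $\cX_0$ has affine stabilizers.

The same remark shows that, for an affine map $\cY\to\cX$, the stack $L\cY$ is the full preimage of $L\cX$ in $\Map(E,\cY)$. It is thus a Weil restriction along $\pi$. The formula for $\Spec\Sym V$ follows by adjunction. Weil restriction along $\pi$ preserves closed immersions, and hence affine maps. The rest of (2) holds because the image of a homogeneous map is a single point.

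For the first part of (3), it suffices by (2) to treat $\bP(\cF)\to\cX$, with $\cX$ classical and $\cF$ coherent. Let $f=g\circ q$ be homogeneous. The underived pullback $f^*\cF$ comes from a representation of $H$. So it is an iterated extension of bundles $q^*\chi$, and it is semistable of degree zero. A lift of $f$ is an invertible quotient of $f^*\cF$. If the lift is homogeneous, the quotient has degree zero. Conversely, an invertible quotient of degree zero is isomorphic to some $q^*\chi$, and the quotient map descends to $BH_K$ since $q^*$ is fully faithful. Hence
\begin{equation}\label{eq:deg}
\text{a lift of $f$ is homogeneous if and only if it pulls $\cO(1)$ back to degree zero.}
\end{equation}
By semistability, every coherent quotient of $f^*\cF$ of rank one and degree zero is invertible. So $t_0L\bP(\cF)$ is a relative Quot scheme over $t_0L\cX$, and it is proper.

If $\cY\to\cX$ is smooth, then $\bL_{L\cY/L\cX}=(\bL_{\cY/\cX})_E$ is perfect in degrees $\ge-1$. So $L\cY\to L\cX$ is quasi-smooth, which gives the second part of (3).

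For (4), recall that $t_0\cX$ has a finite stratification whose strata are quasi-affine over stacks $B\mathrm{GL}_n$ \cite[Proposition 2.6]{HR1}. Every homogeneous map factors through a stratum. Now use (2) and the quasi-compactness of $LB\mathrm{GL}_n$.
\end{proof}

\subsection{Localization}
\begin{proposition}\label{prop:loc}
If $M\subset\Map(E,\cX)$ is a quasi-compact invariant open substack containing $L\cX$, then $\Tate(M,\cO)\to\Tate(L\cX,\cO)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $Z$ be the reduced complement of $L\cX$ in $M$. For $f\in Z$ the image of $\Gamma_f$ in $E_K$ is finite, so $\Gamma_f$ is affine. Hence $[Z/E]$ has finite cohomological dimension, and $\Tate(Z,-)=0$.

The fibre of the map from $\cO_M$ to the pushforward of $\cO_{L\cX}$ is bounded above. Each of its cohomology sheaves is the union of the subsheaves killed by powers of the ideal of $Z$. We conclude by parts (3) and (2) of Lemma \ref{lem:tate}.
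\end{proof}

\begin{definition}
An open substack $U\subset L\cX$ is \emph{saturated} if, for every map $b=BA\times S\to\cX$ with $b\in\cB$, its preimage in $Lb$ is the preimage of an open subset $U_b\subset E_A$.
\end{definition}

The space underlying $\Ell(\Pi b)$ is that of $E_A$. So the sets $U_b$ define an open subset of $\Ell(\Pi\cX)$, which we also call $U$. We put
$$\HP_E(\cX;U)=\Tate(U,\cO),\qquad \El(\cX;U)=\El(\Pi\cX;U)=\lim_{b\to\cX}\El(\Pi b;U_b).$$
Both are sheaves in $U$. The preimage of $U$ under a map $\cY\to\cX$ is saturated, and we again call it $U$.

The whole of $L\cX$ is saturated. So is every open substack of $LBG$, for any linear algebraic group $G$. Indeed, a map $BA\times S\to BG$ gives the same conjugacy class of homomorphisms $A\to G$ at all points of $S$.

\section{Descent and invariance}

\begin{lemma}\label{lem:cartan}
Let $\cY\to\cX$ be affine, and let $\bG_m$ act on $\cY$ over $\cX$. Let $\cA=\bigoplus\cA_n$ be the pushforward of $\cO_{L\cY}$ to $L\cX$, graded by this action. Then $\cA_n$ is negligible for $n\ne0$. In particular $\Sym^nV_E$ is negligible for $n>0$ and $V$ connective and almost perfect.
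\end{lemma}

\begin{proof}
The action map $L\bG_m\times_kL\cY\to L\cY$ lies over $L\cX$. It is equivariant for $E$, and for $\bG_m$ acting on the source through the first factor. So it gives a map of equivariant complexes $\cA_n\to\cO(L\bG_m)_n\otimes_k\cA$. The unit of $L\bG_m$ and the projection $\cA\to\cA_n$ give a retraction of this map. The target is negligible by Lemma \ref{lem:HKR}. For the last claim take $\cY=\Spec\Sym V$.
\end{proof}

Take for example $\pt\to B\bG_m$. Then $\cA=\bigoplus_n\delta_n$, where $\delta_n$ is a line bundle on the divisor $\{0\}\times B\bG_m$ of $E^\vee\times B\bG_m$. The sheaves $\delta_n$ with $n\ne0$ are negligible, and $\delta_0$ is the structure sheaf of the divisor.

Put $\Theta=[\bA^1/\bG_m]$. A smooth divisor $\cD$ in a smooth stack $\cX$ corresponds to a smooth map $\cX\to\Theta$. Let $\mathfrak D$ be the pullback of $\cX$ along the map $\Theta\times\bA^1\to\Theta$, $(\ell,s)\mapsto s\ell$. It is smooth over $\Theta$ by means of $\ell$, with divisor $\cD\times\bA^1$. Its fibres at $s=1$ and $s=0$ are $\cX$ and the normal bundle $\cN$ of $\cD$. For a functor $F$ and a closed substack $\cZ\subset\cY$, write $F_\cZ(\cY)$ for the fibre of $F(\cY)\to F(\cY\setminus\cZ)$.

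\begin{proposition}\label{prop:descent}
Fix a preorientation of $\sE$ and a saturated open $U\subset L\cX$. Let $F$ be either of the functors $\HP_E(-;U)$ and $\El(-;U)$ on stacks over $\cX$.
\begin{enumerate}
\item $F$ satisfies descent for finite open covers.
\item If $p:\cY\to\cX$ is a torsor under a vector bundle, then $F(\cX)\simeq F(\cY)$.
\item Let $\cZ\to\cX$ be a closed immersion. Let $p:\cY\to\cX$ be a composite of projective maps which is an isomorphism away from $\cZ$. Then
$$F(\cX)\simeq F(\cY)\times_{F(\cY\times_\cX\cZ)}F(\cZ).$$
In particular, taking $\cY$ empty, $F(\cX)\simeq F(\cX_{\mathrm{red}})$.
\item If $\cY_\bullet$ is the \v Cech nerve of the bundle of full flags in a vector bundle on $\cX$, then $F(\cX)\simeq\Tot F(\cY_\bullet)$.
\item If $\cX$ is smooth and $\cD$ is a smooth divisor, the restriction maps
$$F_\cD(\cX)\longleftarrow F_{\cD\times\bA^1}(\mathfrak D)\longrightarrow F_\cD(\cN)$$
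are equivalences.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof for $\HP_E$]
Statement (1) follows from Proposition \ref{prop:L}(2).

(2) The algebra $p_*\cO$ is free on a pointed vector bundle $\cO\to Q$, with locally free quotient $V$. Let $\cO\to Q'$ be the pushout of $\pi_+\cO\to Q_E$ along the counit $\pi_+\cO\to\cO$. By adjunction, $(Lp)_*\cO$ is the free algebra on this pointed complex, namely $\colim_n\Sym^nQ'$. The successive cones are $\Sym^nV_E$. They have uniformly bounded Tor-amplitude, since $V_E$ is perfect in degrees $[-1,0]$. By Lemma \ref{lem:cartan},
\begin{equation}\label{eq:homotopy}
\text{the cone of }\cO\to(Lp)_*\cO\text{ is negligible.}
\end{equation}

(3) Write $j:L\cZ\to L\cX$. Let $I$ and $C$ be the cones of $\cO\to j_*\cO$ and $\cO\to(Lp)_*\cO$. By Proposition \ref{prop:L}(1) and base change, it suffices to show that $C\otimes I$ is negligible.

Since $Lp$ is proper, $C$ is bounded above with coherent cohomology sheaves. These are supported on $L\cZ$. So each truncation $\tau^{\ge-n}C$ is a finite extension of complexes of the form $j_*\cG$. We have $j_*\cG\otimes I=j_*(\cG\otimes j^*I)$, and the tower $(\tau^{\ge-n}C)\otimes I$ converges. It is therefore enough to show that $j^*I$ is negligible.

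Now $j^*I$ is the augmentation ideal $J$ of the algebra $j^*j_*\cO$. It lies in degrees $\le-1$, because $j$ is a closed immersion. Consider its derived powers $J^{(n)}$. Locally they are given by word length in a semi-free model with generators in degrees $\le-1$. So $J^{(n)}$ lies in degrees $\le-n$, and
$$J^{(n)}/J^{(n+1)}=\Sym^n\bL_{L\cZ/L\cX}=\Sym^n(\bL_{\cZ/\cX})_E.$$
These complexes are negligible by Lemma \ref{lem:cartan}, and the tower $J\to J/J^{(n)}$ converges.

(4) Let $B\subset\mathrm{GL}_n$ be a Borel subgroup, and let $\cA$ be the pushforward of $\cO$ along $LBB\to LB\mathrm{GL}_n$. It is perfect by Proposition \ref{prop:L}(3). Its fibre at the trivial bundle is $\cO(L(\mathrm{GL}_n/B))$, which has Euler characteristic $\sum_j(-1)^j\chi(\Omega^j_{\mathrm{GL}_n/B})=n!$. The fibres of $LB\mathrm{GL}_n$ over $k$ are connected, so $\cA$ has Euler characteristic $n!$ everywhere. Hence the composite
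$$\cO\to\cA\to\mathcal{E}nd(\cA)\xrightarrow{\mathrm{tr}}\cO$$
is invertible, and the unit of $\cA$ splits equivariantly. If $I$ now denotes the fibre of the unit, then $I\to\cO$ is null. The fibre of $\cO\to\Tot_m\cA^{\otimes\bullet+1}$ is $I^{\otimes m+1}$, so this tower of fibres has null transition maps. That property survives pullback to $U$ and application of $\Tate$.

(5) We first compute on $L\Theta$. Let $z$ be a local equation for the zero section of $E^\vee$. The pushforward of the Poincar\'e bundle to $E^\vee$ is locally the complex $\cO\xrightarrow{z}\cO$. By Proposition \ref{prop:L}(2), $L\Theta$ is therefore classical. Locally over $E^\vee$ it is the quotient of $\{zt=0\}\subset E^\vee\times\bA^1$ by $\bG_m$, which scales the coordinate $t$. The closed substack $LB\bG_m$ is $\{t=0\}$, and its complement is $L(\pt)$.

Let $\mathcal K$ be the fibre of $\cO\to\cO[t^{-1}]$. Then $\cH^0(\mathcal K)=(z)$ is an equivariant line bundle $\vartheta$ on $LB\bG_m$, and $\cH^1(\mathcal K)=k[t^{\pm1}]/k[t]$. The filtration of $\cH^1(\mathcal K)$ by order of pole is equivariant. Its graded pieces are the pushforwards from $LB\bG_m$ of the sheaves $\delta_n$ with $n<0$, so they are negligible.

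Let $\cY\to\Theta$ be smooth, with divisor $\cZ$. Then $L\cY\to L\Theta$ has finite Tor-amplitude. The pullback of $\cH^1(\mathcal K)$ is thus a uniformly bounded filtered colimit of negligible complexes. By Lemma \ref{lem:tate}(3), $\Tate$ kills it on every open substack. So the map $\cH^0(\mathcal K)\to\mathcal K$ induces an equivalence
$$\Tate(L\cZ\times_{L\cX}U,\vartheta)\simeq F_\cZ(\cY),$$
natural for maps over $\Theta$. Apply this to $\cX\to\mathfrak D\leftarrow\cN$. The two maps in (5) become restriction along the sections $1$ and $0$ of $\cD\times\bA^1\to\cD$, with coefficients in $\vartheta$. They are equivalences by \eqref{eq:homotopy}.
\end{proof}

\begin{proof}[Proof for $\El$]
By Lemma \ref{lem:Pi}, it suffices to check that $\cY\mapsto|\cY^A|$ sends each diagram to a colimit diagram. In (1)--(4) we may pull back along a map $S\to\cX^A$, because colimits of presheaves are universal. If the truncation of $\cY\times_\cX(BA\times S)$ is $[Y/A]$, then $\cY^A$ pulls back to the fixed scheme $Y^A$.

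In (1) we obtain an open cover of $S$. In (2), $Y^A$ is a torsor under the invariant subbundle. In (3), $Y^A\to S$ is proper and an isomorphism away from the preimage of $\cZ$, so the square of analytic spaces is a homotopy pushout. In (4), $Y^A\to S$ has Zariski local sections.

For (5), note that $\Theta^A$ is the disjoint union of $\Theta$ and one copy of $B\bG_m$ for each non-trivial character of $A$. The map $\cX^A\to\Theta^A$ is smooth, since $A$ is linearly reductive. Over a copy of $B\bG_m$ we have $\cX^A=\cD^A=\cN^A$ and $\mathfrak D^A=\cD^A\times\bA^1$, and the claim is clear. Over $\Theta$, the stack $\mathfrak D^A$ is the deformation space of the smooth divisor $\cD^A\subset\cX^A$. Deformation spaces commute with smooth base change. By descent we are reduced to a smooth divisor $D$ in a smooth affine scheme $X$, with normal bundle $N$. There the tubular neighbourhood theorem shows that the maps of pairs from $(X,X\setminus D)$ and $(N,N\setminus D)$ to $(\mathfrak D,\mathfrak D\setminus (D\times\bA^1))$ are homotopy pushout squares.
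\end{proof}

\section{The local model}

\begin{proposition}\label{prop:local}
There is a canonical preorientation $e$ of $\sE$, and an equivalence of $E_\infty$-algebras $\HP_E(b;U)\simeq\El(b;U)$ over $R$. It is natural in $b\in\cB$, in the saturated open $U$, and in $(k,E)$.
\end{proposition}

\begin{proof}
\emph{Step 1: two functors to spectral schemes.} Let $b=BA\times S$. The map $[LBA/E]\to E_A\times_kBE$ is an $A$-gerbe, so it pushes $\cO$ forward to $\cO$. For an affine open $V\subset E_A$, Lemma \ref{lem:HKR} over the smooth ring $\cO(V)$ then gives
$$\HP_E(b;V)\simeq\cO(V)\otimes_kR^{S^\an}.$$
Hence the space of $E_A$, with the sheaf $\HP_E(b;-)$, is a nonconnective spectral scheme
\begin{equation}\label{eq:X}
\sX(b)\simeq E_A\times_k\Spec R^{S^\an}.
\end{equation}
This identification is natural in the group $A$ and the scheme $S$. An arbitrary map $b\to b'$ determines a homomorphism $A\to A'$ and a map of ringed spaces over $E_A\to E_{A'}$. Restricting to a point of $S$ shows that this map is local. So $\sX$ is a functor from $\cB$ to nonconnective spectral $R$-schemes. It preserves finite products by \eqref{eq:X}.

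For any preorientation, the sheaves $\El(b;-)$ define a second such functor $\sY$. By (E1) it also satisfies \eqref{eq:X}, naturally in $A$ and $S$. We must extend the resulting identification of $\sX$ with $\sY$ to all of $\cB$.

\emph{Step 2: reconstruction.} Let $\sZ$ be $\sX$ or $\sY$. It sends the abelian group object $B\bG_m$ to $\sE$. Writing $\Pic(b)=\mathrm{Map}(b,B\bG_m)$, we get a natural map of connective $\bZ$-modules
$$c^\sZ_b:\Pic(b)\to\sE(\sZ(b)).$$
For a connective $\bZ$-module $P$, let $\uHom(P,\sE)$ be the presheaf $Z\mapsto\mathrm{Map}_\bZ(P,\sE(Z))$. The projection $b\to S=\Spec H^0(b,\cO)$ is natural in $b$. So we have a map, natural in $b\in\cB$,
\begin{equation}\label{eq:recon}
\sZ(b)\longrightarrow\sZ(S)\times_{\uHom(\Pic(S),\sE)}\uHom(\Pic(b),\sE).
\end{equation}
Since $\Pic(b)=\hat A\oplus\Pic(S)$, this is the product of $\sZ(S)$ with the map $\sZ(BA)\to\uHom(\hat A,\sE)$. The latter is tautologically an equivalence when $A$ is a torus. A general $A$ is the kernel of a surjection of tori, and both sides turn this presentation into a fibre sequence. Hence \eqref{eq:recon} is an equivalence.

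It follows that $\sZ$ is determined by three things: the group $\sE$, the functor $S\mapsto\sZ(S)=\Spec R^{S^\an}$, and the transformation $c^\sZ_S$ on connected affine schemes. The first two are the same for $\sX$ and $\sY$.

\emph{Step 3: the preorientation.} We have $\sE(R^{S^\an})=\mathrm{Map}(S^\an,\sE(R))$. As a presheaf in $S$, this is the value at $\sE(R)$ of the right adjoint of $|-|$. Both adjoints preserve finite products, so the adjunction passes to abelian group objects. Thus giving $c^\sZ$ on affine schemes amounts to giving a map of abelian group objects
$$BS^1=|B\bG_m|\longrightarrow\sE(R).$$
Let $e$ be the map that corresponds to $c^\sX$, and use $e$ to define $\sY$. By (E2), $c^\sY$ also corresponds to $e$. Hence $\sX\simeq\sY$.

The functor $\sX$ commutes with base change in $k$, by \eqref{eq:X}. So the same argument applies in the category of compatible families of spectral schemes, indexed by all pairs $(k,E)$. This gives naturality in $(k,E)$.
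\end{proof}

From now on $\El$ is defined using $e$.

\begin{lemma}\label{lem:torsor}
Let $\cX\to B\bG_m$ classify a torsor $\cP$. Let $V\subset E^\vee$ be an affine open on which the zero section has an equation $z$, and let $U\subset L\cX$ be a saturated open lying over $V$. Then the natural map
$$\HP_E(\cX;U)/z=\HP_E(\cX;U)\otimes_{\HP_E(B\bG_m;V)}\HP_E(\pt;V)\longrightarrow\HP_E(\cP;U)$$
is an equivalence.
\end{lemma}

\begin{proof}
By base change, this is the map $\Tate(U,\delta_0)\to\Tate(U,\bigoplus_n\delta_n)$, where the sheaves are pulled back to $U$. The $\delta_n$ have Tor-amplitude in $[-1,0]$, so $\bigoplus_{n\ne0}\delta_n$ is negligible.
\end{proof}

\begin{corollary}\label{cor:or}
The preorientation $e$ is an orientation.
\end{corollary}

\begin{proof}
Take $\cX=\pt$ in Lemma \ref{lem:torsor}. It shows that $\sX$ preserves the fibre product $\bG_m=\pt\times_{B\bG_m}\pt$. Hence so does $\sY$. By (E2), this says that the map $\Spec R^{S^1}\to\Omega\sE$ defined by $e$ is an equivalence.
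\end{proof}

\section{The comparison theorem}

\subsection{The proof}
Proposition \ref{prop:local} gives a map of $E_\infty$-algebras
\begin{equation}\label{eq:comp}
\HP_E(\cX;U)\longrightarrow\lim_{b\to\cX}\HP_E(b;U)\simeq\El(\cX;U),
\end{equation}
natural in $\cX$, $U$ and $(k,E)$.

\begin{theorem}\label{thm:main}
The map \eqref{eq:comp} is an equivalence for every stack $\cX$ and every saturated open $U\subset L\cX$.
\end{theorem}

Together with Corollary \ref{cor:or} this gives Theorem \ref{B}, since all open substacks of $LBG$ are saturated. Call $\cX$ \emph{good} if the theorem holds for $\cX$ and all saturated $U$. Objects of $\cB$ are good.

\begin{lemma}\label{lem:divisor}
Let $\cD$ be a smooth divisor in a smooth stack $\cX$. If $\cD$ and $\cX\setminus\cD$ are good, then so is $\cX$.
\end{lemma}

\begin{proof}
Fix $U$, and let $\Phi$ be the fibre of \eqref{eq:comp}, as a functor on stacks over $\cX$. Put $\cP=\cN\setminus\cD$. By Proposition \ref{prop:descent}(5) and (2),
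$$\Phi(\cX)=\Phi_\cD(\cX)\simeq\Phi_\cD(\cN),\qquad\Phi(\cN)=\Phi(\cD)=0.$$
So it remains to show that $\Phi(\cP)=0$. This claim is local on the preimage of $U$ in $L\cD$. We may therefore replace $U$ by a saturated open of $L\cD$ that lies over some $V$ as in Lemma \ref{lem:torsor}.

For $b=BA\times S\to\cD$, put $\cP_b=\cP\times_\cD b$. Zariski locally on $S$ it is $[\bG_m/A]\times S$, where $A$ acts through a character $\chi$. The stack $[\bG_m/A]$ is a gerbe banded by $\ker\chi$ over a point or over $\bG_m$, and such gerbes are trivial. So $\cP_b$ is good by Proposition \ref{prop:descent}(1). Colimits of presheaves on $\cB$ are universal, so $\Pi\cP=\colim_b\Pi\cP_b$.

We now use Lemma \ref{lem:torsor} and the goodness of $\cD$. Omitting $U$ from the notation, we get
$$\HP_E(\cP)=\HP_E(\cD)/z=\lim_b\HP_E(b)/z=\lim_b\HP_E(\cP_b)=\lim_b\El(\cP_b)=\El(\cP).$$
By naturality the composite is \eqref{eq:comp}.
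\end{proof}

\begin{lemma}\label{lem:induction}
Let $\cX_0$ be a classical stack. Let $\mathcal S$ be the class of classical stacks admitting a schematic separated map to $\cX_0$. If every non-empty smooth member of $\mathcal S$ has a non-empty good open substack, then all members of $\mathcal S$ are good.
\end{lemma}

\begin{proof}
The stabilizers of $\cX_0$ have bounded dimension. So the dimensions of non-empty members of $\mathcal S$ are bounded below, and we may argue by induction on dimension. By Proposition \ref{prop:descent}(3), derived and non-reduced structures can be ignored.

First let $\cX\in\mathcal S$ be smooth. We may assume it is connected, so that it has a dense good open substack. Stratify the complement by smooth substacks, and add the strata one at a time. This reduces us to the case where $\cX\setminus\cZ$ is good, for a smooth nowhere dense closed substack $\cZ$. Let $\cY$ be the blow-up of $\cX$ along $\cZ$, with exceptional divisor $\cD$. By induction $\cZ$ and $\cD$ are good. Then $\cY$ is good by Lemma \ref{lem:divisor}, and $\cX$ is good by Proposition \ref{prop:descent}(3).

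Now let $\cX\in\mathcal S$ be reduced. Functorial resolution of singularities applies to Artin stacks \cite[\S5.1]{Te}. It gives a composite of blow-ups $\cY\to\cX$ with $\cY$ smooth. This map is an isomorphism away from a nowhere dense closed substack $\cZ$, whose preimage is also nowhere dense. We have just seen that $\cY$ is good. The substack $\cZ$ and its preimage are good by induction. Apply Proposition \ref{prop:descent}(3) again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be a torus. A non-empty smooth separated $T$-scheme has a non-empty invariant open subscheme $T/A\times S$, with $S$ affine and acted on trivially \cite[Proposition 4.10]{Th}. Its quotient is $BA\times S$, which is good. By Lemma \ref{lem:induction} with $\cX_0=BT$, the stack $[X/T]$ is good for every separated $T$-scheme $X$ of finite type.

Next let $G=\mathrm{GL}_n$ act on such a scheme $X$, and let $T\subset B$ be a maximal torus and a Borel subgroup. The map $BT\to BB$ is a composite of torsors under line bundles. So the stacks $[(X\times(G/B)^m)/B]$ are good by Proposition \ref{prop:descent}(2). They form the \v Cech nerve of $[X/B]\to[X/G]$, so $[X/G]$ is good by Proposition \ref{prop:descent}(4).

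Finally, every non-empty classical stack has a non-empty open substack $[X/\mathrm{GL}_n]$ with $X$ quasi-affine \cite[Proposition 2.6]{HR1}. By Lemma \ref{lem:induction} with $\cX_0=t_0\cX$, the stack $t_0\cX$ is good. Hence $\cX$ is good.
\end{proof}

\subsection{Topological modular forms}\label{sec:tmf}
\begin{proof}[Proof of Theorem \ref{C}]
Write the complex moduli stack of elliptic curves as $[\Spec k/\Delta]$, where $\Spec k$ classifies full level $3$ structures and $\Delta=\mathrm{GL}_2(\mathbb F_3)$. Let $E$ be the universal curve over $k$. The components of $\Spec k$ are open subsets of $\bA^1$, so $\omega$ is trivial.

Oriented elliptic curves are classified by $\mathcal M^{or}=(\mathcal M_{ell},\cO^{\mathrm{top}})$ \cite[\S7]{Lu2}. Thus $(\sE,e)$ gives a map
$$[\Spec R/\Delta]\longrightarrow\mathcal M^{or}\times\Spec\bC.$$
It is an isomorphism on underlying classical stacks, because $E^\vee\cong E$. Both structure sheaves are even and weakly $2$-periodic, so the map is an equivalence.

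The stack of genus one curves is $[BE/\Delta]$. Hence $\mathfrak W=[[M/E]/\Delta]$ for some $M$ as in Proposition \ref{prop:loc}. Theorem \ref{thm:main} and its naturality in $(k,E)$ give
$$\mathrm{TMF}_\bC(\Pi\cX)\simeq\HP_E(\cX)^{h\Delta}\simeq\Tate(M,\cO)^{h\Delta}.$$
The canonical generator of $H^2(BE,\omega)$ is $\Delta$-invariant. Its $n$th power identifies $H^i\Tate(M,\cO)$ with $H^{i+2n}\Tate(M,\omega^n)$. By Lemma \ref{lem:tate}(1), the latter is $H^{i+2n}([M/E],\omega^n)$ once $i+2n$ is at least the cohomological dimension of $M$. Now take $\Delta$-invariants.
\end{proof}

\section{Reductive groups and Grojnowski's sheaf}\label{sec:G}

In this section $k=\bC$. We fix a uniformization $\bC\to E^\vee$. For each torus $T$ it gives a map $\exp:\ft\to E_T$.

\subsection{Tori}
Let $Y$ be a finite $T^c$-complex. Let $\cH(Y)$ be the analytic sheaf on $\ft$ defined by the periodized equivariant cochains $C^*(Y_{hT^c};\bC)\otimes R$. For $x\in E_T$, let $Y^x$ be the locus of points whose stabilizer $A^c$ satisfies $x\in E_A$.

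Grojnowski's sheaf \cite{Gr} is glued from the sheaves $\cH(Y^x)$, each carried to a small ball around $x$ by $x+\exp$. If the balls around $x$ and $x'$ meet, then $x'=x+\exp(v)$ for a small vector $v$. This vector lies in the complexified Lie algebra of every stabilizer of $Y^x\cap Y^{x'}$. The transition map is obtained by restricting to $Y^x\cap Y^{x'}$, which is an equivalence on the overlap, and translating by $v$.

Write $\El_T(Y)$ for the sheaf $V\mapsto\El([Y/T^c];V)$ on $E_T$. The following compatibility is part of the motivation for \cite{Lu1,GM}. We include a proof.

\begin{proposition}\label{prop:groj}
The sheaf $\El_T(Y)$ is Grojnowski's sheaf, compatibly with automorphisms of the pair $(T,Y)$.
\end{proposition}

\begin{proof}
Let $O$ be an orbit with stabilizer $A^c$. It is a torsor under $(T/A)^c$, so it defines a point of the classifying space of that group. The orientation sends this point to an $R$-point $\epsilon_O$ of the formal group of $E_{T/A}$. Apply $\Ell$ to the square $[O/T^c]=\BB T\times_{\BB(T/A)}\pt$. By (E1) and (E2) we get, functorially in $O$,
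\begin{equation}\label{eq:orbit1}
\El_T(O)=\cO_{E_T}\otimes_{\cO_{E_{T/A}},\,\epsilon_O}R.
\end{equation}

The exponential identifies the formal group of $E^\vee$ with $\widehat\bG_a$. It carries $e$ to an invertible element $\beta\in\pi_2R$. For each torus, identify $\cO(\ft)\otimes R$ with $C^*(BT^c;\bC)\otimes R$ by $\chi\mapsto\beta c_1(\chi)$. By the definition of $c_1$, evaluation at the point $O$ is then the map $\cO(\ft/\fa)\to R$ given by $\log\epsilon_O$. The same square gives, functorially in $O$,
\begin{equation}\label{eq:orbit2}
C^*(O_{hT^c};\bC)\otimes R=\cO(\ft)\otimes_{\cO(\ft/\fa),\,\log\epsilon_O}R.
\end{equation}

Suppose that $x\in E_A$. Then $x+\exp:\ft\to E_T$ lies over $\exp:\ft/\fa\to E_{T/A}$. The preimage of $E_A$ in $\ft$ is a disjoint union of translates of $\fa$. Along $\fa$, the analytic pullback of \eqref{eq:orbit1} and the analytification of \eqref{eq:orbit2} are both equal to
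\begin{equation}\label{eq:orbit3}
\cO^\an_\ft|_\fa\otimes_{\cO^\an_{\ft/\fa,0},\,\log\epsilon_O}R.
\end{equation}
Passing to finite limits over orbits, we obtain natural maps of algebras
$$\kappa_x:(x+\exp)^*\El_T(Y)\to(x+\exp)^*\El_T(Y^x)\to\cH(Y^x).$$
They are equivalences near $0$, since orbits with $x\notin E_A$ contribute nothing near $x$.

If $v\in\fa$, replacing $x$ by $x+\exp(v)$ changes the identification with \eqref{eq:orbit3} by the translation by $v$ on the first factor. These translations compose strictly and are functorial in $O$. So the descent datum defined by the charts $\kappa_x$ is Grojnowski's, and GAGA finishes the proof. All the constructions commute with automorphisms of $(T,Y)$.
\end{proof}

\subsection{Connected reductive groups}
Let $G$ be connected reductive, with maximal torus $T$, Borel subgroup $B$ and Weyl group $W$. Let $\cG$ be the stack of semistable bundles in the component of the trivial $G$-bundle. Its coarse moduli space is $E_T/W$ \cite{Las}.

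A bundle in that component is homogeneous if and only if it is semistable. Indeed, the adjoint bundle of a homogeneous bundle is semistable. Conversely, a semistable bundle gives a semistable vector bundle of degree zero in a faithful representation. Since $BG\to B\mathrm{GL}_n$ is affine, the bundle is homogeneous by the proof of Proposition \ref{prop:L}. So $\cG$ is open and closed in $LBG$.

Let $L^0[X/G]$ be the preimage of $\cG$ in $L[X/G]$, and let $p$ be its projection to $E_T/W$. We define $\cHP_E^{int}([X/G])$ as the sheaf $V\mapsto\Tate(p^{-1}V,\cO)$, and drop the superscript when $G=T$. The next lemma shows that this agrees with \cite{ST}. As the identification $E_G=E_T/W$ made there requires, we read ``degree zero'' as ``in the component of the trivial bundle''.

\begin{lemma}\label{lem:qc}
If $X$ is smooth and quasi-projective, then $L^0[X/G]$ is the stack of quasi-constant maps whose underlying bundle lies in $\cG$.
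\end{lemma}

\begin{proof}
A map is quasi-constant if its connected component contains a map that factors through the classifying stack of a finite abelian group. By \cite{Su}, $X$ embeds equivariantly in a projective space with a linear action. The pullback of $\cO(1)$ by a quasi-constant map has degree zero. If the underlying bundle lies in $\cG$, the map is homogeneous by \eqref{eq:deg}.

Conversely, write a homogeneous $\bC$-point as $g\circ q$, as in Lemma \ref{lem:factor}. Torsion points meet every component of $E_A$, and $\bG_a$-bundles degenerate to the trivial one. So $q$ deforms to a bundle induced from a finite subgroup of $A$, and $g\circ q$ is quasi-constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
A $B$-bundle of degree zero degenerates to a $T$-bundle of degree zero. By Proposition \ref{prop:open}, $LBB$ is thus the stack of all $B$-bundles of degree zero. The map $\gamma:LBB\to\cG$ is the elliptic Grothendieck--Springer resolution, whose use here was proposed in \cite[\S7]{ST}. It is a proper map of smooth connected stacks. Over a dense open subset of $E_T/W$ it is a $W$-torsor, and there it coincides with $\delta:LBT\to\cG$ \cite[Theorem 2.2]{BZN2}.

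The canonical bundle of $LBB$ is the determinant of cohomology of the adjoint bundle. Filtering by root spaces shows that it is pulled back from $LBT=E_T\times BT$. It has weight zero, since line bundles of degree zero on $E$ have Euler characteristic zero. So it comes from $E_T$, and it is trivial locally on $E_T/W$. By Grauert--Riemenschneider vanishing, $\gamma_*\cO$ is concentrated in degree zero. It is therefore the normalization of $\cO_\cG$ in the generic $W$-torsor. Hence $W$ acts on it, compatibly with $E$, and $(\gamma_*\cO)^W=\cO$.

The map $\delta$ is affine, so $\delta_*\cO$ is also in degree zero. The group $W$ acts on it through the action on $BT$ over $BG$. The map $\gamma_*\cO\to\delta_*\cO$ is $W$-equivariant, because this holds generically and $LBT$ is integral. Its cone is negligible by \eqref{eq:homotopy}. Taking invariants, the cone of $\cO\to(\delta_*\cO)^W$ is negligible. Pulling back to $L^0[X/G]$ gives
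$$\cHP_E^{int}([X/G])\simeq\cHP_E([X/T])^W.$$

The space $X^\an$ has the equivariant homotopy type of a finite $G^c$-complex \cite{PS}. Theorem \ref{thm:main}, Lemma \ref{lem:Pi} and Proposition \ref{prop:groj} identify $\cHP_E([X/T])$ with Grojnowski's $T$-equivariant sheaf, compatibly with $W$. The $W$-invariants of that sheaf are $\El_G^{\mathrm{Groj}}(X^\an)$ by definition.
\end{proof}

\end{document}
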